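\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{theo}[prop]{Theorem}
\theoremstyle{definition}
\newtheorem{df}[prop]{Definition}
\newtheorem{ex}[prop]{Example}
\newtheorem{nota}[prop]{Notation}
\newtheorem{const}[prop]{Construction}

\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\te}{\otimes}
\newcommand{\hG}{\widehat{G}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\umap}{\underline{\mathrm{Map}}}
\newcommand{\Mod}{\mathrm{Mod}}
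\newcommand{\QCoh}{\mathrm{QCoh}}
\newcommand{\Spf}{\mathrm{Spf}}
\newcommand{\Tot}{\operatorname{Tot}}
\newcommand{\thick}{\mathrm{thick}}
\newcommand{\Loc}{\mathrm{Loc}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Def}{\mathrm{Def}}
\newcommand{\CatDef}{\mathrm{CatDef}}
\newcommand{\SimDef}{\mathrm{SimDef}}
\newcommand{\ObjDef}{\mathrm{ObjDef}}
\newcommand{\PrL}{\mathrm{Pr}^{\mathrm{L}}}

\title{Generators and odd curvature in deformations of categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $k$ be a field of characteristic zero and $\C$ a $k$-linear $\infty$-category with a compact generator. We prove, with no boundedness assumption, that every deformation of $\C$ over a commutative artinian dg-algebra, and every formal deformation over a complete local noetherian algebra, has a compact generator. When the self-extensions of the generator vanish in high degrees, we determine which curved deformations over such a base are actual deformations: those whose characteristic classes of odd degree each vanish on some compact generator. Over $k[[t]]$ all these classes are zero, and one recovers the theorem of Blanc, Katzarkov and Pandit in characteristic zero.
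\end{abstract}

\tableofcontents

\section{Introduction}

Let $k$ be a field of characteristic zero. The Hochschild complex of a dg-algebra over $k$ parametrizes its curved deformations, and a curved algebra need not have enough modules to define a deformation of the derived category. Keller and Lowen \cite{KL} showed that the curvature cannot always be removed by passing to a Morita equivalent algebra. Deciding when it can be removed is known as the curvature problem. This paper gives a necessary and sufficient condition for cohomologically bounded above algebras over commutative bases.

\medskip
\textbf{The deformation functors.}
We use the formulation of Lurie \cite[\S5.3]{DAGX}. Let $\C$ be a compactly generated $k$-linear $\infty$-category and $A$ an artinian algebra. Write $\CatDef_\C(A)$ for the space of presentable $A$-linear $\infty$-categories $\Y$ equipped with an equivalence $\Y\te_Ak\simeq\C$, and $\CatDef^c_\C(A)$ for the subspace on which $\Y$ is compactly generated. There is a natural map
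$$\theta_\C:\CatDef_\C(A)\longrightarrow\CatDef^\wedge_\C(A)$$
to the formal moduli problem of the Hochschild complex. We call the points of the target \emph{curved deformations}. Two questions arise: which curved deformations come from a deformation $\Y$, and when does $\Y$ have a compact generator?

\medskip
\textbf{Earlier results.}
Suppose that $\C$ has a compact generator $G$ with $\Ext^m_\C(G,G)=0$ for $m\gg0$. Blanc, Katzarkov and Pandit \cite[Thms 1.1, 1.2]{BKP} prove, over any field, that $\CatDef^c_\C(k[[t]])\simeq\CatDef^\wedge_\C(k[[t]])$ and that each of these formal deformations has a compact generator. Lowen and Van den Bergh \cite{LV2} had obtained a related bijection. They also showed that a curved deformation over $k[t]/t^{n+1}$ can be uncurved if it extends to the next order. Both arguments replace $G$ by the cone of a class of degree $2$, and both rest on the regularity of $k[[t]]$.

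Over singular bases, compact generators have been obtained from extra structure: unobstructible objects in \cite[\S5.3]{DAGX}, open coverings in \cite{To, LV1}, and invertibility in \cite[\S5.6]{St}. In another direction, Genovese, Lowen, Symons and Van den Bergh \cite{GLSV} and Iwanari \cite{Iw} show that Hochschild cohomology governs the deformations of a category together with a suitable t-structure.

\subsection{Main results}

A \emph{base} will mean a commutative artinian dg-algebra over $k$, or a complete local noetherian $k$-algebra, with residue field $k$ in both cases. For $i\geq0$, let $T^i(A)$ be the Andr\'e--Quillen cohomology group formed by the homotopy classes of augmented maps $\xi:A\to k\oplus k[i]$. A curved deformation $\alpha$ over $A$ has \emph{characteristic classes}
$$\xi_*\alpha\in\pi_0\CatDef^\wedge_\C(k\oplus k[i])=\HH^{i+2}(\C),\qquad \xi\in T^i(A).$$
We call a class $\phi\in\HH^m(\C)$ \emph{removable} if its value $\phi_E\in\Ext^m_\C(E,E)$ is zero for some compact generator $E$ of $\C$.

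\begin{theo}\label{introA}\emph{(See Theorem \ref{thmimage}).} ---
Let $\C$ be a $k$-linear $\infty$-category with a compact generator $G$ such that $\Ext^m_\C(G,G)=0$ for $m\gg0$. For every base $A$, the map $\theta_\C$ induces a homotopy equivalence
$$\CatDef^c_\C(A)\simeq\left\{\alpha\in\CatDef^\wedge_\C(A)\ \middle|\ \begin{array}{l}\xi_*\alpha\text{ is removable for all}\\ \text{odd $i$ and all }\xi\in T^i(A)\end{array}\right\},$$
where the right hand side is a union of connected components.
\end{theo}

The condition is imposed on one class at a time, and the generator may vary with the class. Nothing is required of the classes of even degree, in particular of the curvature classes of degree $2$.

For $A=k[[t_1,\dots,t_n]]$ the groups $T^i(A)$ vanish for $i>0$, so there is no condition. The case $n=1$ is the main theorem of \cite{BKP}. For $A=k[t]/t^{n+1}$ there is exactly one condition: the obstruction in $\HH^3(\C)$ to extending $\alpha$ to the next order must be removable. The sufficient condition of \cite{LV2} is that this obstruction be zero.

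The main ingredient is the following theorem, which needs no boundedness. The deformation is not assumed to be compactly generated.

\begin{theo}\label{introB}\emph{(See Theorem \ref{thmgen}).} ---
Let $\C$ be any $k$-linear $\infty$-category with a compact generator. Every deformation of $\C$ over an artinian base has a compact generator. Every formal deformation over a complete base has a compatible family of compact generators.
\end{theo}

Theorem \ref{introA} also characterizes the categories whose deformation theory is entirely governed by Hochschild cohomology.

\begin{cor}\label{introC}\emph{(See Corollary \ref{corfmp} and Proposition \ref{propcomplete}).} ---
For $\C$ as in Theorem \ref{introA}, the map $\CatDef^c_\C(A)\to\CatDef^\wedge_\C(A)$ is an equivalence for every base $A$ if and only if every Hochschild class of odd degree $\geq3$ is removable. This holds if $\C$ has a left complete t-structure, compatible with filtered colimits, for which $\umap_\C(G,-)$ has finite amplitude.
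\end{cor}

The last condition is satisfied by smooth dg-algebras with cohomology bounded above, proper or not, and by quasi-compact quasi-separated schemes. For smooth proper varieties the question is raised in \cite[Rem 11.3]{Ku}. Example \ref{exsphere} gives a proper category with a class that is not removable.

To prove Theorem \ref{introB} we resolve $k$ over $A$ by adjoining variables, and remove them one by one. An odd variable is handled by a cone, as in \cite{BKP, LV2}. An even variable $b$ spans an infinite polynomial algebra and needs a new argument. We invert the operator $h=\partial/\partial b$ and observe that conjugation by $h^\lambda$ places infinitely many shifts of the generator in one algebraic family. We extend this family over $\PP^1$ and use the linear equivalence of divisors to move shifts of the generator to arbitrary positions. The error terms do not depend on how many shifts are moved, so the errors of two such constructions can be made to cancel each other.

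We do not treat fields of positive characteristic, nor artinian $\mathbb{E}_2$-algebras that are not commutative. We do not know whether Theorem \ref{introB} holds over the latter.

\subsection{General conventions}

\begin{itemize}
\item The field $k$ has characteristic zero. Linear $\infty$-categories are presentable and stable, and $\PrL_A$ is the $\infty$-category of $A$-linear ones. For $\Y\in\PrL_A$ and a commutative $A$-algebra $A'$ we write $\Y_{A'}=\Y\te_AA'=\Mod_{A'}(\Y)$. Compact objects form the subcategory $\Y^c$, and $\umap$ denotes mapping complexes.
\item Commutative algebras are $\mathbb{E}_\infty$-algebras over $k$, or equivalently commutative dg-algebras. \emph{Artinian} means commutative and connective, with finite dimensional total homotopy and with $\pi_0$ local of residue field $k$. Maps between augmented algebras are augmented.
\item Gradings are cohomological and $\pi_i=H^{-i}$. We index t-structures homologically and assume that they are accessible. Tensor products are derived.
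\item For a dg-algebra $U$, $D(U)$ is the $\infty$-category of right modules. A module is \emph{finite semifree} if it has a finite basis in which the differential is strictly triangular.
\item $\thick(E)$ and $\Loc(E)$ are the thick and the localizing subcategories generated by $E$. We say that $E$ \emph{generates} $\Y$ if $\Loc(E)=\Y$.
\item For classes of objects $\mathcal{A}$ and $\mathcal{B}$, the class $\mathcal{A}*\mathcal{B}$ consists of the middle terms of fiber sequences $M'\to M\to M''$ with $M'\in\mathcal{A}$ and $M''\in\mathcal{B}$. This operation is associative. An object is \emph{cellular on $E$} if it lies in some $E[n_1]*\dots*E[n_a]$.
\item References to \cite{BKP} follow the numbering of the arXiv version.
\end{itemize}

\section{Reminders on linear categories and their deformations}

\subsection{Compact objects}

Let $\D$ be a compactly generated stable $\infty$-category. We use the following facts, the first two due to Neeman and Thomason \cite{Ne, Th}.
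\begin{itemize}
\item[(N1)] Let $\mathcal{E}$ be a set of compact objects. A compact object of $\D$ lying in $\Loc(\mathcal{E})$ lies in $\thick(\mathcal{E})$. The quotient $\D/\Loc(\mathcal{E})$ is compactly generated. For each compact object $T$ of the quotient, $T\oplus T[1]$ is the image of a compact object of $\D$.
\item[(N2)] If $T\in\thick(E)$, then $T\oplus T[1]$ is cellular on $E$.
\item[(N3)] If $E$ is compact, every object of $\Loc(E)$ is a filtered colimit of objects cellular on $E$.
\end{itemize}

\subsection{Descent}

\begin{lem}\label{lemnak}
Let $A'\to A''$ be a map of commutative algebras such that $A'\in\thick(A'')$ in $\Mod_{A'}$. Let $\Y$ be a localizing subcategory of an $A'$-linear $\infty$-category $\D$.
\begin{enumerate}
\item The restriction to $A'$ of a generator of $\Y_{A''}$ generates $\Y$.
\item If $E\in\D$ and $E\te_{A'}A''$ generates $\Y_{A''}$, then $E$ lies in $\Y$ and generates it.
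\end{enumerate}
\end{lem}

\begin{proof}
The hypothesis gives $\Loc(M)=\Loc(M\te_{A'}A'')$ in $\D$ for every $M$. Since restriction preserves colimits, this proves (1) by taking $M\in\Y$. Then (2) follows from (1) by taking $M=E$.
\end{proof}

If $A$ is artinian, then $A\in\thick(k)$. In particular $A\to k$ is descendable, and by Mathew's descent theorem \cite[Prop 3.45]{Ma} the symmetric monoidal functor
\begin{equation}\label{descent}
\PrL_A\longrightarrow\Tot\,\PrL_{k^{\te_A(\bullet+1)}}
\end{equation}
is an equivalence.

\begin{lem}\label{lemembed}
Let $A$ be a commutative dg-algebra which is artinian, and let $\Y\in\PrL_A$ be such that $\Y_k$ has a compact generator $G$. Then there are a dg-algebra $U$ over $A$ and an $A$-linear identification of $\Y$ with a localizing subcategory of $D(U)$, under which $G$ is a perfect $U\te_Ak$-module.
\end{lem}

\begin{proof}
The image of $\Y$ under \eqref{descent} is termwise compactly generated, hence termwise dualizable. So $\Y$ is dualizable over $A$, and also over the sphere spectrum because $\Mod_A$ is rigid. For such a category and a large regular cardinal $\kappa$, the colimit functor $\D=\mathrm{Ind}(\Y^\kappa)\to\Y$ has a fully faithful left adjoint (see \cite[\S D.7]{SAG}, \cite[\S1]{Ef}). Both functors preserve colimits. They are $A$-linear, since perfect $A$-modules preserve $\Y^\kappa$ and are dualizable. The adjunction therefore survives base change, so $G$ is compact in $\D_k$.

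Hence $G\in\thick(P\te_Ak)$ for some compact $P\in\D$. By Lemma \ref{lemnak}(1) we have $\Y\subseteq\Loc(P)$, and $\Loc(P)\simeq D(U)$ for a dg-model $U$ of the endomorphism algebra of $P$.
\end{proof}

\subsection{Deformation functors}

All deformation functors are restricted to artinian algebras. For an augmented commutative algebra $A$, let $\Spf(A)$ be the functor $\Map(A,-)$ on artinian algebras. As in \cite{BKP}, we extend a functor $X$ to such an $A$ by
$$X(A)=\Map(\Spf(A),X)=\lim_{A\to A'}X(A'),$$
where $A'$ runs over the artinian $A$-algebras. For a complete local noetherian $A$ this is $\lim_nX(A/\mathfrak{m}^n)$, by \cite[Lem 6.3.3]{DAGXII}.

We call $\C$ \emph{tame} if it has a compact generator $G$ with $\Ext^m_\C(G,G)=0$ for $m\gg0$. All compact generators then have this property. We need the following known facts.
\begin{itemize}
\item[(D1)] $\CatDef^\wedge_\C$ is a formal moduli problem, and $\pi_0\CatDef^\wedge_\C(k\oplus k[i])=\HH^{i+2}(\C)$ \cite[Thm 5.3.16]{DAGX}.
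\item[(D2)] If $\C$ is tame, $\theta_\C$ induces an equivalence $\Omega\CatDef_\C\simeq\Omega\CatDef^\wedge_\C$ of loop spaces at the trivial deformation (\cite[Prop 5.3.21]{DAGX}, \cite[Rem A.3]{BKP}).
\item[(D3)] For $E\in\C$, the deformations of $E$, of the pair $(\C,E)$ and of $\C$ form a fiber sequence $\ObjDef_E\to\SimDef_{(\C,E)}\to\CatDef_\C$. So do the associated formal moduli problems. The map $\ObjDef_E\to\ObjDef^\wedge_E$ is an inclusion of components. A class $\phi\in\HH^{i+2}(\C)$ lifts to $\SimDef^\wedge_{(\C,E)}(k\oplus k[i])$ if and only if $\phi_E=0$ \cite[\S3.2, Props 4.3, 4.7, Rem 4.10]{BKP}.
\item[(D4)] In the $\infty$-category of formal moduli problems, each $X$ is the geometric realization of the \v{C}ech nerve of $\ast\to X$ \cite[Prop 2.15]{BKP}.
\end{itemize}

\section{Removing a polynomial variable}\label{seckey}

\begin{nota}
In this section $e\geq2$ is an even integer, $V$ is a dg-algebra over $k$, and $\eta\in V$ is a graded central cocycle of degree $1-e$. We put $W=V[b]$, where $b$ is central of degree $-e$ and $db=\eta$. The derivation $\partial=\partial/\partial b$ of $W$ has degree $e$, commutes with $d$, and is locally nilpotent.
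\end{nota}

The whole section is devoted to the following statement.

\begin{prop}\label{propkey}
Let $G$ be a perfect $W$-module such that the $W$-module $G^\sharp=G\te_VW$ lies in $\Loc(G)$. Then there is a perfect $V$-module $E$ with $\thick(E\te_VW)=\thick(G)$.
\end{prop}

The hypothesis and the conclusion depend only on $\thick(G)$. By (N2) we may therefore assume that
\begin{equation}\label{double}
G=G'\oplus G'[1],\qquad G'=G''\oplus G''[1],\qquad G''\text{ finite semifree.}
\end{equation}

\subsection{Differential operators}

\begin{const}\label{constops}
Let $h$ be a symbol of degree $e$ with $dh=0$. Consider the dg-algebras of differential and of pseudodifferential operators
$$R=\bigoplus_{n\geq0}Wh^n\ \subset\ S=\bigoplus_{n\in\Z}Wh^n,\qquad h^nw=\sum_{j\geq0}\binom{n}{j}\partial^j(w)h^{n-j}.$$
The sums are finite, and $S$ is the Ore localization of $R$ at $h$. Thus $S=\bigcup_nh^{-n}R=\bigcup_nRh^{-n}$ and $S\te_RS\simeq S$. For a variable $\lambda$ of degree $0$, define
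$$\sigma_\lambda:S\longrightarrow S\te k[\lambda],\qquad\sigma_\lambda(wh^n)=\sum_{j\geq0}\binom{-\lambda}{j}\partial^j(w)h^{n-j}.$$
At an integer $n$ we have $\sigma_n(s)=h^{-n}sh^n$. A polynomial identity that holds on the integers holds identically. Hence $\sigma_\lambda$ is a map of dg-algebras, and $\sigma_\lambda\sigma_\mu=\sigma_{\lambda+\mu}$. The formula also shows that $S$ is a union of finite dimensional subspaces stable under all the $\sigma_n$. This interpolation of conjugations is the one used in Mathieu's twisted localization \cite[\S4]{Mt}.

For an $S$-module $M$, let $M_\lambda$ be its extension of scalars along $\sigma_\lambda$. On finite semifree modules this amounts to applying $\sigma_\lambda$ to all matrix entries. For a field extension $K/k$ and $\nu\in K$, we get in the same way an autoequivalence $M\mapsto M_\nu$ of $D(S\te K)$, and
\begin{equation}\label{shift}
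(M_\nu)_{\nu'}\simeq M_{\nu+\nu'},\qquad M_n\simeq M[en]\quad(n\in\Z).
\end{equation}
On a finite semifree module, the second isomorphism is the scalar matrix $h^n$.
\end{const}

The next lemma is a form of Kashiwara's lemma.

\begin{lem}\label{lemkash}
Let $M$ be a perfect $R$-module with $M\te_RS\simeq0$. Then $M[1]\simeq M\te_R(S/R)$, and the underlying $W$-module of $M$ is $E\te_VW$ for a perfect $V$-module $E$.
\end{lem}

\begin{proof}
The first claim follows from the fiber sequence $R\to S\to S/R$. The right module $S/R$ has an increasing filtration with quotients shifts of $R/hR$. Hence $M\in\Loc(R/hR)$, and $M\in\thick(R/hR)$ by (N1).

Now $R/hR=W$ is a $(V,R)$-bimodule, on which $h$ acts by $-\partial$. Its derived endomorphism complex over $R$ is the fiber of $\partial:W\to W[e]$. This fiber is $V$, because $k$ has characteristic zero. Thus $-\te_VW$ is an equivalence from perfect $V$-modules to $\thick(R/hR)$.
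\end{proof}

Put $F=G\te_WR$ and $\hG=G\te_WS$. In view of Lemma \ref{lemkash}, we want many objects of $\thick(F)$ that vanish when $h$ is inverted. There is no cone of $h$ on $F$ to use, since $h$ need not commute with the differential of $G$.

\begin{df}
An $S$-module is \emph{liftable} if it is equivalent to $X\te_RS$ for some $R$-module $X$ cellular on $F$.
\end{df}

\begin{lem}\label{lemfamily}
Under the hypothesis of Proposition \ref{propkey}, the following hold.
\begin{enumerate}
\item In $D(W)$ we have $F\te_R(S/R)\simeq G^\sharp[e]$ and $G\in\thick(G^\sharp)$.
\item In $D(S\te k[\lambda])$ we have $\hG_\lambda\in\thick(\hG\te k[\lambda])$.
\item Every object of $\thick(\hG)$ is a direct summand of a liftable module.
\end{enumerate}
\end{lem}

\begin{proof}
Let $x=1\te b-b\te1\in W\te_VW$, a cocycle of degree $-e$. Taylor's formula gives
$$G^\sharp=\bigoplus_{n\geq0}Gx^n,\qquad(gx^n)\cdot w=\sum_{j\geq0}\frac{1}{j!}\,g\,\partial^j(w)\,x^{n+j}.$$
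In particular $G$ is the cone of $x:G^\sharp[e]\to G^\sharp$. On the other hand, with symbols $h^{\lambda+n}$ of degree $en$, the underlying $W$-module of $\hG_\lambda$ is
$$\bigoplus_{n\in\Z}(G\te k[\lambda])h^{\lambda+n},\qquad(gh^{\beta})\cdot w=\sum_{j\geq0}\binom{\beta}{j}g\,\partial^j(w)\,h^{\beta-j}.$$
In both descriptions the differential is that of $G$.

Let $\kappa$ be a residue field of $k[\lambda]$. Choose $n_0\in\Z$ such that $\beta=\lambda+n_0\in\kappa$ is not a nonnegative integer. By the two formulas above, the map
$$gx^n\longmapsto\beta(\beta-1)\cdots(\beta-n+1)\,gh^{\beta-n}$$
is $W$-linear. It identifies $G^\sharp[-en_0]\te\kappa$ with the submodule of $\hG_\lambda\te_{k[\lambda]}\kappa$ formed by the terms with $n\leq n_0$. The case $\lambda=0$, $n_0=-1$ completes the proof of (1).

In general, the quotient by this submodule has an increasing filtration whose quotients are shifts of $G\te\kappa$. So $\hG_\lambda\te_{k[\lambda]}\kappa$ lies in $\Loc(G)$. The residue fields generate $D(k[\lambda])$ as a localizing subcategory. Hence the $W$-modules $\hG_\lambda$ and $\hG$ lie in $\Loc(G)$. So does $F$, by its filtration by the order in $h$.

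Let $Q$ be either $R$ or $S\te k[\lambda]$, and let $M$ be a $Q$-module whose underlying $W$-module lies in $\Loc(G)$. We claim that $M\in\Loc(G\te_WQ)$. Indeed, there is a fiber sequence $M'\to M\to M''$ with $M'\in\Loc(G\te_WQ)$ and $\umap_W(G,M'')\simeq0$. We have just seen that $G\te_WQ\in\Loc(G)$. So $M''\in\Loc(G)$, and $M''\simeq0$.

Applying the claim to the perfect module $\hG_\lambda$ and using (N1) gives (2). For $T\in\thick(\hG)$, the claim and (N3) show that the underlying $R$-module of $T$ is a filtered colimit of modules $X$ cellular on $F$. Then $T\simeq T\te_RS$ is the colimit of the $X\te_RS$. Being compact, $T$ is a summand of one of them, which proves (3).
\end{proof}

The lemma applies equally to $G'$ and $G''$, and it applies after any extension of the field $k$. We omit such extensions from the notation. By (2), each functor $M\mapsto M_\nu$ preserves $\thick(\hG)$.

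\subsection{Filtrations with generic parameters}

\begin{nota}
For a field extension $K/k$ and $\nu\in K$, let $\N_\nu$ be the class of modules $M_\nu$ with $M$ liftable over $K$. It contains $0$ and $\hG_\nu$, and it is closed under shifts and finite direct sums.
\end{nota}

\begin{lem}\label{lemgeneric}
There is an integer $m$ such that, over the field of rational functions $K=k(t_1,\dots,t_m)$,
$$\hG\in\N_{t_1}*\N_{t_2}*\dots*\N_{t_m}.$$
\end{lem}

\begin{proof}
We use repeatedly that filtrations can be added: if $M\in M_1*\dots*M_r$ and $M'\in M'_1*\dots*M'_r$, then $M\oplus M'\in(M_1\oplus M'_1)*\dots*(M_r\oplus M'_r)$.

\emph{Step 1: extension to $\PP^1$.} Let $\mathcal{T}=\Loc(\hG)\subseteq D(S)$. Then $\mathcal{T}\te_k\QCoh(\mathbb{A}^1)$ is the quotient of $\mathcal{T}\te_k\QCoh(\PP^1)$ by the localizing subcategory generated by the compact object $\hG\boxtimes\Oo_\infty$. By Lemma \ref{lemfamily}(2), (N1) and \eqref{double}, the family $(G'\te_WS)_\lambda$ extends to a compact object $\mathcal{G}'$ over $\PP^1$. So $\mathcal{G}=\mathcal{G}'\oplus\mathcal{G}'[1]$ extends $\hG_\lambda$. Over each field $K\supseteq k$ we get an exact functor
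$$\Phi:\mathrm{Perf}(\PP^1_K)\longrightarrow\thick(\hG),\qquad\Phi(\mathcal{F})=\Gamma(\PP^1_K,\mathcal{G}\te\mathcal{F}),$$
with $\Phi(\Oo_\nu)\simeq\hG_\nu$ for $\nu\in K$. Put
$$P=\bigoplus_{r=0}^{e-1}\Phi(\Oo)[r].$$
This object is defined over $k$ and has the form $T\oplus T[1]$.

\emph{Step 2: moving points.} Call an \emph{$n$-layer} a direct sum of at most $n$ objects $\hG_\nu[j]$, where the $j$ are arbitrary integers and the $\nu\in K$ are pairwise distinct modulo $\Z$. We claim that, for every $n$-layer $L$ and all $\mu_1,\dots,\mu_n\in K$,
\begin{equation}\label{move}
L\in P*\N_{\mu_1}*\dots*\N_{\mu_n}*P[1].
\end{equation}
By \eqref{shift} we can reduce each $j$ modulo $e$. So $L\simeq\bigoplus_{r=0}^{e-1}\Phi(\Oo_{D_r})[r]$ for reduced divisors $D_r\subset\mathbb{A}^1_K$ of degree at most $n$. If $D$ is such a divisor, of degree $l$, then $\Oo_D\in\Oo(D)*\Oo[1]$, and
$$\Oo(D)\simeq\Oo(\mu_1+\dots+\mu_l)\in\Oo*\Oo_{\mu_1}*\dots*\Oo_{\mu_l}.$$
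Here $\mu_1+\dots+\mu_l$ is a sum of divisors. Apply $\Phi$, insert zero objects at $\mu_{l+1},\dots,\mu_n$, shift by $r$, and add over $r$. This gives \eqref{move}.

\emph{Step 3: a complement for $P$.} Work over $k(t)$. By Lemma \ref{lemfamily}(3) there is $Z'$ such that $P_{-t}\oplus Z'$ is liftable. This sum is cellular on $\hG$, and so is $P_{-t}$ by (N2). Hence $Z'$, the cone of the inclusion, is cellular on $\hG$. Setting $Z(t)=Z'_t$, we get integers $a\geq1$ and $j_1,\dots,j_a$ with
\begin{equation}\label{complement}
P\oplus Z(t)\in\N_t,\qquad Z(t)\in\hG_t[j_1]*\dots*\hG_t[j_a].
\end{equation}
Substituting any transcendental element of $K$ for $t$ preserves \eqref{complement}, with the same $a$.

\emph{Step 4: cancelling the complements.} Put $n=2a+1$ and $m=2a(n+2)$. Cut the list $t_1,\dots,t_m$ into $2a$ consecutive blocks $I_1,\dots,I_{2a}$ of length $n+2$. For a block $I=(s,\mu_1,\dots,\mu_n,s')$ put
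$$\N_I=\N_s*\N_{\mu_1}*\dots*\N_{\mu_n}*\N_{s'},\qquad Z_I=Z(s)\oplus Z(s')[1].$$
By \eqref{move} and \eqref{complement},
\begin{equation}\label{absorb}
L\oplus Z_I\in\N_I\quad\text{for every $n$-layer }L.
\end{equation}
Note that $Z_I$ does not depend on $L$. Let
$$Z^+=Z_{I_1}\oplus\dots\oplus Z_{I_a},\qquad Z^-=Z_{I_{a+1}}\oplus\dots\oplus Z_{I_{2a}}.$$
Each of these is a sum of $2a$ shifted objects $Z(t_i)$, with distinct $t_i$. Adding the filtrations \eqref{complement}, we see that each lies in a product $L_1*\dots*L_a$ of $2a$-layers. Since $\hG=\hG_0$ can be added to the first layer, $\hG\oplus Z^-$ lies in such a product of $n$-layers.

Apply \eqref{absorb} to the $a$ layers of $\hG\oplus Z^-$ with the blocks $I_1,\dots,I_a$, and to the $a$ layers of $Z^+$ with the blocks $I_{a+1},\dots,I_{2a}$. We obtain
$$\hG\oplus Z^-\oplus Z^+\in\N_{I_1}*\dots*\N_{I_a},\qquad Z^+\oplus Z^-\in\N_{I_{a+1}}*\dots*\N_{I_{2a}}.$$
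The lemma follows, because $\hG\in(\hG\oplus Z^-\oplus Z^+)*(Z^+\oplus Z^-)[1]$.
\end{proof}

\subsection{Specialization}

\begin{proof}[Proof of Proposition \ref{propkey}]
We first write Lemma \ref{lemgeneric} in terms of matrices. It provides finite semifree $R\te K$-modules $X^1,\dots,X^m$, each an iterated cone of shifts of $F$, and a homotopy equivalence
$$f=(f_i):\hG\longrightarrow T=\bigoplus_{i=1}^m(X^i\te_RS)_{t_i}.$$
The differential of $T$ consists of the differentials of the summands, together with matrices $a_{ij}$ from the $j$-th summand to the $i$-th for $i<j$. Choose also a homotopy inverse of $f$ and the two homotopies. All these data have finitely many matrix entries. They lie in $\Sigma\te k[t_1,\dots,t_m][1/\Delta]$, for a nonzero polynomial $\Delta$ and a finite dimensional subspace $\Sigma\subset S$ stable under all the $\sigma_n$. Choose $c\geq0$ with $\Sigma\subset Rh^{-c}$.

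Fix $N\geq0$. The integer points $(n_1,\dots,n_m)$ satisfying
$$n_1-n_2\geq N+c,\quad\dots,\quad n_{m-1}-n_m\geq N+c,\quad n_m\geq N+c$$
are Zariski dense, so $\Delta$ is nonzero at one of them. Specialize all the data at this point. Then identify $(X^i\te_RS)_{n_i}$ with $X^i[en_i]\te_RS$ by means of $h^{n_i}$, as in \eqref{shift}. The matrices $a_{ij}$ and $f_i$ become
$$h^{n_i}a_{ij}h^{-n_j}=\sigma_{-n_i}(a_{ij})\,h^{n_i-n_j},\qquad h^{n_i}f_i=\sigma_{-n_i}(f_i)\,h^{n_i}.$$
Their entries lie in $Rh^N$. As $R$ is a dg-subalgebra of $S$, they define an $R$-module $Y_N\in X^1[en_1]*\dots*X^m[en_m]$ and a map
$$f^{(N)}:F\longrightarrow Y_N$$
with entries in $Rh^N$, which becomes an equivalence over $S$.

Let $M_N$ be the fiber of $f^{(N)}$. It lies in $\thick(F)$, so its underlying $W$-module lies in $\Loc(G)$. By Lemma \ref{lemkash} this $W$-module is $E_N\te_VW$ with $E_N$ perfect, and so it lies in $\thick(G)$ by (N1). The same lemma gives a fiber sequence of $W$-modules
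$$M_N[1]\longrightarrow F\te_R(S/R)\xrightarrow{\ f^{(N)}\ }Y_N\te_R(S/R).$$
Each element of $S/R$ is killed by left multiplication by $h^N$ for $N\gg0$. Hence each element of $F\te_R(S/R)$ is killed by $f^{(N)}$ for $N\gg0$. It follows that every map from a finite semifree $W$-module to $F\te_R(S/R)\simeq G^\sharp[e]$ factors in $D(W)$ through some $M_N[1]$.

Let $\mathcal{M}\subseteq D(W)$ be the localizing subcategory generated by the $M_N$. Write $G^\sharp[e]$ as a filtered colimit of finite semifree modules. All the structure maps to the colimit vanish in $D(W)/\mathcal{M}$. So in this quotient every map from a compact object to $G^\sharp[e]$ is zero. The quotient is compactly generated by (N1), so $G^\sharp\in\mathcal{M}$. By Lemma \ref{lemfamily}(1) we get $G\in\mathcal{M}$, and by (N1) we get $G\in\thick(M_0\oplus\dots\oplus M_N)$ for some $N$. We take $E=E_0\oplus\dots\oplus E_N$.
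\end{proof}

\section{Generators and curvature over commutative bases}

We first lift generators. We then describe the image of $\theta_\C$ by a condition on the holonomy of a curved deformation, and reduce this condition to the odd characteristic classes.

\subsection{Existence of generators}

\begin{theo}\label{thmgen}
Let $\C$ be a $k$-linear $\infty$-category with a compact generator.
\begin{enumerate}
\item Every deformation $\Y$ of $\C$ over an artinian algebra $A$ has a compact generator. In particular $\CatDef^c_\C(A)=\CatDef_\C(A)$.
\item Let $A$ be a complete local noetherian $k$-algebra with residue field $k$, and let $\{\Y_{A'}\}$ be a point of $\CatDef_\C(A)$. Then there are compact generators $E_{A'}\in\Y_{A'}$, for all artinian $A$-algebras $A'$, compatible with base change.
\end{enumerate}
\end{theo}

\begin{proof}
(1) Represent $A$ by a commutative dg-algebra in degrees $\leq0$ with $A^0$ noetherian and local. For instance, take a semifree model with finitely many generators in each degree and localize it at the augmentation. Let $\mathfrak{m}$ be the augmentation ideal. We use an acyclic closure of $k$ over $A$. It is the union $A_\infty\simeq k$ of a sequence
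$$A=A_0\subset A_1\subset A_2\subset\cdots,\qquad A_{j+1}=A_j[b_j],$$
where $b_j$ is a free graded commutative variable of negative degree. By Gulliksen's minimality theorem, in the form \cite[Thm 6.3.4]{Av}, we have $db_j\in\mathfrak{m}A_j$.

Let $G$ be a compact generator of $\Y_{A_\infty}\simeq\C$. Embed $\Y$ in $D(U)$ as in Lemma \ref{lemembed}, and put $U_j=U\te_AA_j$. We show that each $\Y_{A_j}\subseteq D(U_j)$ is generated by a perfect $U_j$-module. The case $j=0$ is the assertion.

\emph{Large $j$.} The $\infty$-category of perfect modules commutes with filtered colimits of algebras. So for large $j$ the module $G$ comes from a compatible system of perfect $U_j$-modules $G_j$. Consider the perfect modules $G_j\te_AA_\infty$ and $A_j\te_AG$ over $U_j\te_AA_\infty$. For $j=\infty$ they are the two base changes of $G$ to $A_\infty\te_AA_\infty$. Both then generate $\Y_{A_\infty\te_AA_\infty}$, so each lies in the thick subcategory generated by the other. This involves finitely many cones and retracts, so it is already true for all large finite $j$. For these $j$, the module $G_j\te_AA_\infty$ generates $\Y_{A_j\te_AA_\infty}$, because $A_j\te_AG$ does. Since $A\in\thick(k)$, Lemma \ref{lemnak}(2) shows that $G_j$ generates $\Y_{A_j}$.

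We now descend on $j$. Let $G_{j+1}$ be a perfect generator of $\Y_{A_{j+1}}$.

\emph{The variable $b_j$ is odd.} Then $A_{j+1}$ is the cone of $z=db_j$ on $A_j$. As $z$ vanishes in $A_j\te_Ak$, we have $A_j[z^{-1}]\te_Ak\simeq0$, and so $A_j[z^{-1}]\simeq0$. Thus $z$ is nilpotent in cohomology, and $A_j\in\thick(A_{j+1})$. The restriction of $G_{j+1}$ to $U_j$ is perfect, and it generates $\Y_{A_j}$ by Lemma \ref{lemnak}(1).

\emph{The variable $b_j$ is even.} Put $V=U_j$ and $W=U_{j+1}$. The module $G_{j+1}\te_VW$ lies in $\Y_{A_{j+1}}=\Loc(G_{j+1})$. By Proposition \ref{propkey}, there is a perfect $V$-module $E$ such that $E\te_VW$ generates $\Y_{A_{j+1}}$. The $A_j$-module $A_j$ is the fiber of $\partial/\partial b_j$ on $A_{j+1}$, so it lies in $\thick(A_{j+1})$. Hence $E$ generates $\Y_{A_j}$ by Lemma \ref{lemnak}(2).

(2) Let $B$ be the Koszul algebra on a finite set of generators of the maximal ideal of $A$. It is an artinian $A$-algebra, so $\Y_B$ has a compact generator $E$ by (1). For an artinian $A$-algebra $A'$, the algebra $B'=B\te_AA'$ is artinian and perfect over $A'$. It is a Koszul algebra on nilpotent elements, so $A'\in\thick(B')$. Let $E_{A'}$ be the restriction of $E\te_BB'$ to $A'$. It is compact because $B'$ is perfect, and it generates by Lemma \ref{lemnak}(1). The construction commutes with base change in $A'$.
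\end{proof}

\subsection{Holonomy}

From now on $\C$ is tame.

\begin{nota}
For an augmented commutative algebra $\Lambda$, let $\Def(\Lambda)$ be the space of $\Lambda$-linear $\infty$-categories with an identification of their reduction with $\C$. It agrees with $\CatDef_\C(\Lambda)$ when $\Lambda$ is artinian, and it maps naturally to $\CatDef^\wedge_\C(\Lambda)$ in general. Put
$$\Aut(\Lambda)=\Omega\Def(\Lambda),\qquad\Aut^\wedge(\Lambda)=\Omega\CatDef^\wedge_\C(\Lambda).$$
Thus $\Aut(\Lambda)$ is the space of $\Lambda$-linear autoequivalences of $\C_\Lambda$ trivialized over $k$.

Call $\Lambda$ \emph{connected} if it is connective, $\pi_0\Lambda=k$, and each $\pi_n\Lambda$ is finite dimensional. Then $\Lambda_n=\tau_{\leq n}\Lambda$ is artinian and $\Spf(\Lambda)$ is the colimit of the $\Spf(\Lambda_n)$. So (D2) gives $\Aut^\wedge(\Lambda)\simeq\lim_n\Aut(\Lambda_n)$. A point of this space is \emph{algebraic} if it comes from $\Aut(\Lambda)$. The algebraic points form a subgroup of $\pi_0\Aut^\wedge(\Lambda)$, and they are preserved by maps of connected algebras. Likewise, an object of $\lim_n\C^c_{\Lambda_n}$ is \emph{algebraic} if it comes from $\C^c_\Lambda$. For $g=(g_n)$ and $E\in\C^c$, we write $g(E)$ for the system $(g_n(E\te\Lambda_n))_n$.
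\end{nota}

\begin{lem}\label{lemalg}
Let $\Lambda$ be connected and let $G$ be any compact generator of $\C$.
\begin{enumerate}
\item The map $\Aut(\Lambda)\to\Aut^\wedge(\Lambda)$ is an inclusion of components. A point $g$ is algebraic if and only if $g(G)$ and $g^{-1}(G)$ are algebraic.
\item Let $N\geq0$ be such that $\Ext^m_\C(G,G)=0$ for $m>N$. If the image of $g$ in $\Aut(\Lambda_N)$ is trivial, then $g$ is algebraic.
\end{enumerate}
\end{lem}

\begin{proof}
Let $B=\umap_\C(G,G)$. By tameness, $B\te\Lambda\simeq\lim_nB\te\Lambda_n$. Hence $\C^c_\Lambda\to\lim_n\C^c_{\Lambda_n}$ is fully faithful. The monoid of $\Lambda$-linear endofunctors of $\C_\Lambda$ preserving compact objects is the space of exact $k$-linear functors $\C^c\to\C^c_\Lambda$. It is therefore a union of components of the limit of the same monoids for the $\Lambda_n$. Since $\C^c=\thick(G)$, these are the components of the functors sending $G$ to an algebraic object. Passing to invertible elements, and to the fiber over the identity of $\C$, gives (1).

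For (2), write $g(G)=(E_n)$, so that $E_N\simeq G\te\Lambda_N$. The fiber of $E_n\to E_{n-1}$ is $G\te\pi_n(\Lambda)[n]$. The obstruction to lifting a map $G\to E_{n-1}$ to $E_n$ lies in $\Ext^{n+1}_\C(G,G)\te\pi_n\Lambda$, which vanishes for $n>N$. So the unit map $G\to E_N$ lifts through the whole tower. The resulting maps $G\te\Lambda_n\to E_n$ are equivalences over $k$, hence equivalences. Thus $g(G)$ is algebraic, and the same argument applies to $g^{-1}$.
\end{proof}

\begin{df}
Let $A$ be artinian. The algebra $H_A=k\te_Ak$ is connected, and $\Spf(H_A)\simeq\Omega\Spf(A)$. The \emph{holonomy} of a curved deformation $\alpha:\Spf(A)\to\CatDef^\wedge_\C$ is the point $g_\alpha\in\Aut^\wedge(H_A)$ given by $\Omega\alpha$.
\end{df}

This is the action of the formal group $\Omega\Spf(A)$ on $\C$ considered in \cite[App.~A]{BKP}. For connected $\Lambda$, the map
\begin{equation}\label{hom}
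\pi_0\Map(H_A,\Lambda)=\pi_1\Map(A,\Lambda)\longrightarrow\pi_0\Aut^\wedge(\Lambda),\qquad u\longmapsto u_*g_\alpha,
\end{equation}
is a group homomorphism, since it is induced by $\alpha$ on fundamental groups.

\begin{prop}\label{prophol}
For $A$ artinian, $\theta_\C:\CatDef_\C(A)\to\CatDef^\wedge_\C(A)$ is the inclusion of the components of those $\alpha$ whose holonomy is algebraic.
\end{prop}

\begin{proof}
Put $\Lambda^\bullet=k^{\te_A(\bullet+1)}$, a cosimplicial connected algebra with $\Lambda^0=k$ and $\Lambda^1=H_A$. By \eqref{descent}, $\CatDef_\C(A)\simeq\Tot\Def(\Lambda^\bullet)$. The simplicial object $\Spf(\Lambda^\bullet)$ is the \v{C}ech nerve of $\ast\to\Spf(A)$. So (D4) gives $\CatDef^\wedge_\C(A)\simeq\Tot\CatDef^\wedge_\C(\Lambda^\bullet)$.

Both cosimplicial spaces are pointed, and contractible in degree $0$. Their totalizations are therefore unchanged if each term is replaced by its base component. Thus $\theta_\C$ is the totalization of
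$$B\Aut(\Lambda^\bullet)\longrightarrow B\Aut^\wedge(\Lambda^\bullet).$$
By Lemma \ref{lemalg}(1) this map has discrete fibers in each degree. The fiber of $\theta_\C$ over $\alpha$ is then the totalization of a cosimplicial set $Q^\bullet$, that is, the equalizer of $Q^0\rightrightarrows Q^1$. Here $Q^0$ is a point, and $Q^1$ is the set of cosets of $\pi_0\Aut(H_A)$ in $\pi_0\Aut^\wedge(H_A)$. The two maps select the trivial coset and the coset of $g_\alpha$. So the fiber is contractible if $g_\alpha$ is algebraic, and empty otherwise.
\end{proof}

\begin{lem}\label{lemremovable}
Let $i\geq0$. A removable class $\phi\in\HH^{i+2}(\C)$, viewed as a curved deformation over $k\oplus k[i]$, has algebraic holonomy.
\end{lem}

\begin{proof}
Let $E$ be a compact generator with $\phi_E=0$. By (D3), $\phi$ lifts to $\SimDef^\wedge_{(\C,E)}$. So the composite of $\Omega\phi$ with the connecting map $\Omega\CatDef^\wedge_\C\to\ObjDef^\wedge_E$ is trivial. This composite is the image of the deformation $g_\phi(E)$ of $E$. As $\ObjDef_E\to\ObjDef^\wedge_E$ is an inclusion of components, $g_\phi(E)$ is the trivial deformation. Then so is $g_\phi^{-1}(E)$, and Lemma \ref{lemalg}(1) applies.
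\end{proof}

\subsection{The image of $\theta_\C$}

We can now prove the main theorem.

\begin{theo}\label{thmimage}
Let $\C$ be tame and let $A$ be a base. The map $\CatDef^c_\C(A)\to\CatDef^\wedge_\C(A)$ is an inclusion of components. A point $\alpha$ lies in its image if and only if $\xi_*\alpha$ is removable for every odd $i$ and every $\xi\in T^i(A)$.
\end{theo}

The remaining ingredient is the following proposition.

\begin{prop}\label{propodd}
Let $A$ be artinian and $\alpha\in\CatDef^\wedge_\C(A)$. Suppose that $\xi_*\alpha$ has algebraic holonomy for every odd $i$ and every $\xi\in T^i(A)$. Then $\alpha$ has algebraic holonomy.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thmimage}]
Assume first that $A$ is artinian. By Theorem \ref{thmgen} and Proposition \ref{prophol}, the map is the inclusion of the components with algebraic holonomy. If the odd characteristic classes of $\alpha$ are removable, then $\alpha$ lies in the image by Lemma \ref{lemremovable} and Proposition \ref{propodd}.

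Conversely, let $\alpha=\theta_\C(\Y)$. By Theorem \ref{thmgen}, $\Y$ has a compact generator. Its reduction $E$ is a compact generator of $\C$, and $\alpha$ lifts to $\SimDef_{(\C,E)}(A)$. By (D3), every class $\xi_*\alpha$ vanishes on $E$.

If $A$ is complete, the map is a limit of inclusions of components, indexed by the artinian $A$-algebras $A'$. So it is again such an inclusion, and $\alpha$ lies in its image if and only if this holds over every $A'$. The maps $A\to k\oplus k[i]$ are exactly the composites $A\to A'\to k\oplus k[i]$, so the artinian case gives the result.
\end{proof}

\begin{cor}\label{corfmp}
For $\C$ tame, the following are equivalent.
\begin{enumerate}
\item The map $\CatDef^c_\C(A)\to\CatDef^\wedge_\C(A)$ is an equivalence for every base $A$.
\item Every class in $\HH^m(\C)$ with $m\geq3$ odd is removable.
\end{enumerate}
\end{cor}

\begin{proof}
This follows from Theorem \ref{thmimage}, since a class in $\HH^{i+2}(\C)$ is its own characteristic class for the identity of $k\oplus k[i]$.
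\end{proof}

\begin{proof}[Proof of Proposition \ref{propodd}]
We write $\Omega\Spf(A)$, up to high degree, as a product of curves. This is the analogue of coordinates of the second kind on a nilpotent Lie group.

Let $L$ be the cotangent space functor on augmented commutative algebras, that is, the left adjoint of $M\mapsto k\oplus M$. Then $T^i(A)$ is dual to the finite dimensional space $\pi_iL(A)$. Since $H_A$ is the suspension of $A$, we have $L(H_A)\simeq L(A)[1]$. Fix $N\geq1$ as in Lemma \ref{lemalg}(2), and choose a basis of $T^i(A)$ for each $0\leq i<N$. For a basis vector $\xi\in T^i(A)$, let $k[x_\xi]$ be the free commutative algebra on a generator in $\pi_{i+1}$. We define $u_\xi:H_A\to k[x_\xi]$ as follows.
\begin{itemize}
\item If $i$ is even, then $k[x_\xi]=k\oplus k[i+1]$, and we let $u_\xi$ be adjoint to $\xi$. The point $(u_\xi)_*g_\alpha$ is algebraic because $k[x_\xi]$ is artinian.
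\item If $i$ is odd, then $k\oplus k[i]$ is a free algebra, so $H_{k\oplus k[i]}=k[x_\xi]$. We let $u_\xi$ be the suspension of $\xi$. The point $(u_\xi)_*g_\alpha$ is the holonomy of $\xi_*\alpha$, so it is algebraic by hypothesis.
\end{itemize}
In both cases $u_\xi$ induces the linear form $\xi$ on cotangent spaces.

Put $\Lambda=\bigotimes_\xi k[x_\xi]$. Let $u$ be the product of the $u_\xi$, in any order, in the group $\pi_0\Map(H_A,\Lambda)$. By \eqref{hom}, $u_*g_\alpha$ is algebraic. The map $L(u)$ is the sum of the $L(u_\xi)$, so it identifies $L(\Lambda)$ with $\tau_{\leq N}L(H_A)$. Hence the relative cotangent complex of $u$ is $(N+2)$-connective. As $u$ is an isomorphism on $\pi_0$, the cofiber of $u$ is then $(N+2)$-connective by \cite[Cor 7.4.3.2]{HA}. In particular $\tau_{\leq N}u$ is an equivalence.

The algebra $\Lambda$ is free on generators in $\pi_1,\dots,\pi_N$. So there is a map $v:\Lambda\to H_A$ with $uv\simeq\mathrm{id}$, and then $\tau_{\leq N}(vu)\simeq\mathrm{id}$. The point $g'=v_*u_*g_\alpha$ is algebraic and agrees with $g_\alpha$ over $\tau_{\leq N}H_A$. By Lemma \ref{lemalg}(2), $(g')^{-1}g_\alpha$ is algebraic. Hence so is $g_\alpha$.
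\end{proof}

\begin{ex}\label{exsphere}
The condition in Theorem \ref{thmimage} can fail for a proper category. Let $B=k\oplus ky$ be the exterior algebra on a generator of degree $3$, and let $\C=D(B)$. Multiplication by $y$ is a class in $\HH^3(\C)$. Suppose that it vanishes on a compact object $E$. By (N2), $E\oplus E[1]$ is represented by a module $M\te B$ with $M$ finite dimensional, with differential $d_0+d_1y$. A nullhomotopy $s_0+s_1y$ of $y$ satisfies
$$[d_0,s_0]=0,\qquad d_1s_0-s_0d_1+[d_0,s_1]=\mathrm{id}_M.$$
So the identity of the finite dimensional space $H^*(M,d_0)$ is an ordinary commutator. Taking traces gives $H^*(M,d_0)=0$, and hence $E\simeq0$. Thus $y$ is not removable, and it does not come from any deformation of $\C$ over $k\oplus k[1]$.
\end{ex}

\subsection{Left complete categories}

The existence of a presentable deformation in the next proposition is close to the main theorem of \cite{Iw}. We deduce it from Proposition \ref{prophol}, and Theorem \ref{thmgen} supplies the compact generator.

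\begin{prop}\label{propcomplete}
Let $\C$ have a compact generator $G$ and a left complete t-structure such that $\C_{\leq0}$ is closed under filtered colimits. Suppose that $\umap_\C(G,-)$ has finite amplitude: for some $c$, we have $G\in\C_{\geq-c}$, and $\umap_\C(G,M)$ is $(-c)$-connective for all $M\in\C_{\geq0}$. Then $\C$ is tame and satisfies the equivalent conditions of Corollary \ref{corfmp}.
\end{prop}

\begin{proof}
Tameness is immediate. By Theorem \ref{thmgen}, Proposition \ref{prophol} and Lemma \ref{lemalg}(1), it is enough to show that every object $(E_n)$ of $\lim_n\C^c_{\Lambda_n}$ is algebraic, for $\Lambda$ connected. Enlarge $c$ so that the amplitude condition holds for $E_0$. Give $\C_\Lambda$ the t-structure for which the forgetful functor to $\C$ is t-exact, and put $E=\lim_nE_n\in\C_\Lambda$.

The fiber of $E_n\to E_{n-1}$ is $E_0\te\pi_n(\Lambda)[n]$, which is $(n-c)$-connective. By left completeness, $E$ is $(-c)$-connective and the fiber of $E\to E_m$ is $(m+1-c)$-connective. For $m\geq n$, the map $E\te_\Lambda\Lambda_n\to E_n$ factors as
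$$E\te_\Lambda\Lambda_n\longrightarrow E_m\te_\Lambda\Lambda_n\longrightarrow E_m\te_{\Lambda_m}\Lambda_n=E_n.$$
The connectivity of both fibers tends to infinity with $m$, so the composite is an equivalence.

It remains to show that $E$ is compact. Put $\Psi=\umap_{\C_\Lambda}(E,-)$. Since $\pi_0\Lambda=k$, each object $M$ of the heart is restricted from $\C$ along $\Lambda\to k$, so $\Psi(M)\simeq\umap_\C(E_0,M)$. Thus, on the heart, $\Psi$ commutes with direct sums and takes $(-c)$-connective values. Writing an $r$-connective $M$ as the limit of its Postnikov tower, we see that $\Psi(M)$ is $(r-c-1)$-connective. If instead $M$ is $(-r)$-truncated, then $\Psi(M)$ is $(c-r)$-truncated, since $E$ is $(-c)$-connective. Hence
$$\pi_0\Psi(M)\simeq\pi_0\Psi(\tau_{\geq-c-2}\tau_{\leq c+2}M)$$
for every $M$. The right hand side commutes with direct sums, so $E$ is compact.
\end{proof}

\begin{ex}
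Proposition \ref{propcomplete} applies to $\QCoh(X)$ with its standard t-structure, for $X$ a quasi-compact quasi-separated $k$-scheme. A compact generator exists by \cite{BV}. It is a perfect complex, and $X$ has finite cohomological dimension.
\end{ex}

\begin{ex}
Proposition \ref{propcomplete} applies to $\C=D(B)$ when $B$ is smooth, that is, perfect as a bimodule, and $H^m(B)=0$ for $m>c$. Let $\C_{\geq0}$ be generated by $B$ under colimits and extensions. Then $\C_{\leq0}$ consists of the modules with no cohomology in negative degrees, and the underlying complex of an object of $\C_{\geq0}$ is $(-c)$-connective. Only left completeness needs a proof.

By smoothness, every module $M$ is a retract of a finite extension of modules $M\te_kB[j]$, with $j$ in a finite set independent of $M$. So there is $c'$ such that all modules with connective underlying complex lie in $\C_{\geq-c'}$. Consequently a sequential limit of objects of $\C_{\geq n+1}$ lies in $\C_{\geq n-c-c'}$. Let $(M_n)$ be a tower with $M_n\simeq\tau_{\leq n}M_{n+1}$, and let $M$ be its limit. The fiber of $M\to M_n$ is a limit of this kind, so $\tau_{\leq r}M\simeq M_r$ for all $r$. Since also $\bigcap_n\C_{\geq n}=0$, the t-structure is left complete.
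\end{ex}

\end{document}
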